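\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\hat}{\widehat}
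\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title[The Hasse principle for almost all twists]{The Hasse principle for almost all twists of a cyclic cubic surface or a del Pezzo surface of degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Building on the recent Selmer converse theorem, we show that every non-singular ternary cubic form rationally represents almost all of the integers that it represents locally. We also show that almost all quadratic twists of any del Pezzo surface of degree two over $\QQ$ satisfy the Hasse principle. The second result rests on a new upper bound for $2$-Selmer groups of elliptic curves.
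\end{abstract}

\maketitle

\section{Introduction}

Fix a non-singular form $F\in\ZZ[x_0,x_1,x_2]$ of degree $3$ or $4$, and put $\ell=6-\deg F$. We study rational points on the surfaces
\begin{equation}\label{eq:X}
X_t:\quad tw^\ell=F(x_0,x_1,x_2),
\end{equation}
as the single coefficient $t$ runs over the non-zero integers. For $\ell=3$ these are the cubic twists of a cyclic cubic surface. For $\ell=2$ they are the quadratic twists of a del Pezzo surface of degree $2$, and every such surface over $\QQ$ occurs.

Local solubility is easy to describe. If $F$ has a non-trivial zero over $\QQ_p$, as it does for all large $p$, then $X_t(\QQ_p)\neq\emptyset$ for every $t$. Hence the $t$ for which $X_t$ is everywhere locally soluble have a positive density, which is a finite product of local densities. Our first result concerns the cubic case.

\begin{theorem}\label{t:cubic}
Let $F$ be a non-singular ternary cubic form. With $o(T)$ exceptions, every integer $0<|t|\leq T$ which is a value of $F$ over each completion of $\QQ$ is a value of $F$ over $\QQ$. Thus $100\%$ of the cubic surfaces \eqref{eq:X} satisfy the Hasse principle.
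\end{theorem}

For instance, if the plane cubic $F=0$ is everywhere locally soluble, then $F$ represents almost every integer, whether or not it represents zero. Exceptions do occur, as the surface $5x_0^3+9x_1^3+10x_2^3=12w^3$ of Cassels and Guy \cite{CG} shows. Three variables are also needed. The form $x^3+y^3$ represents every integer locally, but by Alp\"oge, Bhargava and Shnidman \cite{ABS} it misses a positive proportion of them globally.

In degree $2$ we obtain a statement about an arbitrary surface.

\begin{theorem}\label{t:quartic}
Let $w^2=F(x_0,x_1,x_2)$ be any del Pezzo surface of degree $2$ over $\QQ$. Then the twist $X_t$ satisfies the Hasse principle for all but $o(T)$ of the integers $0<|t|\leq T$.
\end{theorem}

For prime twists there is a better bound on the exceptional set.

\begin{theorem}\label{t:prime}
In either case, and for any $A>0$, there are $O_{F,A}(T(\log T)^{-A})$ primes $q\leq T$ for which $X_q$ fails the Hasse principle.
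\end{theorem}

Colliot-Th\'el\`ene and Sansuc conjectured that the Brauer--Manin obstruction governs the existence of rational points on del Pezzo surfaces. In degrees $2$ and $3$ this is open, which has prompted work on families. Browning \cite{Br} found rational points on a positive proportion of the cubic surfaces $f(x_0,x_1)=g(x_2,x_3)$, using the genus one curves $z^3=f(x,y)$. His paper is our starting point. Browning, Le Boudec and Sawin \cite{BLS} proved the Hasse principle for almost all Fano hypersurfaces of dimension at least $3$, and Browning and Zanoli \cite{BZ} have now done so for cubic surfaces. Frei and Sofos \cite{FS} treat random conic bundles. These results average over all the coefficients, which number $20$ in \cite{BZ}, and give no information about a fixed one-parameter family. For a general $F$ we know of no earlier proof that even a positive proportion of the surfaces \eqref{eq:X} have a rational point.

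A different approach, due to Swinnerton-Dyer \cite{SD}, looks for a genus one curve on the surface whose Selmer group is as small as possible. It formerly required the finiteness of Tate--Shafarevich groups. Over $\QQ$ this hypothesis can be replaced by the following result from the recent preprint \cite[Thm.~1.1]{OA}, on which Theorems \ref{t:cubic}--\ref{t:prime} depend.

\begin{theorem}[OpenAI]\label{t:converse}
Let $E/\QQ$ be an elliptic curve and let $p$ be a prime. If $\Sel_{p^\infty}(E)$ has corank at most $1$, then $\Sha(E)$ is finite.
\end{theorem}

Colliot-Th\'el\`ene and Skorobogatov \cite{CTS} have used this to prove Hasse principles for certain Kummer surfaces and quartic del Pezzo surfaces. In their families the relevant torsion module is the same for every curve. The lines of $\PP^2$ give genus one curves on $X_t$ too, but here the module changes with the line, and the Selmer groups contain class groups that we cannot control.

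We therefore let the Selmer groups be large. Write $t=nq$, with $q$ the largest prime factor of $t$, and take a line for which the Selmer group has order about $h$. As $q$ varies, the Cassels--Tate pairing on this group behaves like a random alternating form. With probability $\gg 1/h$ its radical is spanned by the class of our curve, which then has a rational point by Theorem \ref{t:converse}. Lines with different modules give essentially independent events. A second moment argument therefore succeeds as soon as the number of different modules exceeds $h$ by a small power. The variation of the pairing under twisting was found by Smith \cite{Sm}, and it has been applied to Kummer varieties by Harpaz \cite{Ha} and Morgan \cite{Mo}.

This comparison is very tight. When $\ell=3$ we use $B^2$ lines with discriminants of size $B^6$, and so need an exponent below $1/3$ for the $3$-torsion in quadratic class groups. Chan and Koymans \cite{CK} have recently provided one. When $\ell=2$ we use $B^3$ lines with discriminants of size $B^{12}$, and need an exponent below $1/4$. The exponent $0.2784\dots$ of Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{six} is too large. In \S \ref{s:selmer} we shall reduce it to $1.45/6=0.2416\dots$, measured against the naive height of the curve.

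\begin{theorem}\label{t:selmer}
Let $E:y^2=x^3+a_4x+a_6$ be an elliptic curve with $E(\QQ)[2]=0$, where $a_4,a_6\in\ZZ$ satisfy $|a_4|\leq H^2$ and $|a_6|\leq H^3$. Then $\#\Sel_2(E)\ll H^{1.45}$.
\end{theorem}

The lines are chosen in \S \ref{s:local}, and Theorems \ref{t:cubic}--\ref{t:prime} are deduced in \S \ref{s:global}. On replacing $F$ by $-F$, it is enough to consider $t>0$.

\begin{remark}
The argument does not decide the solubility of any individual $X_t$. Nor does it apply to a general cubic surface, which has no non-trivial twists.
\end{remark}

We write $G$ for the absolute Galois group of $\QQ$, and $G_\Sigma$ for its largest quotient unramified outside a set of places $\Sigma$. The letter $\ve$ denotes an arbitrarily small positive number, which may change from line to line. We often use the bound $C^{\omega(n)}\ll n^\ve$.

\section{A bound for $2$-Selmer groups}\label{s:selmer}

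As in \cite{six}, we turn Selmer elements into integral points on auxiliary elliptic curves, and count these in terms of the ranks. In \cite{six} the ranks are bounded by a first descent. We shall show that a second descent lowers them on average.

\subsection{Ideals in a coset}

\begin{lemma}\label{lem:coset}
Let $Y\geq 2$, let $K$ be a quartic field of absolute discriminant $d\leq Y^6$, and take a subgroup of $\Cl(K)$ of index $n\leq Y^{3/2}$. Let $\Pi(x)$ be the largest number of ideals of norm at most $x$ that lie in one of its cosets. Then $\Pi(Y)\ll Y^{1+\ve}n^{-1/4}$.
\end{lemma}

\begin{proof}
All variables below are at most $Y^{O(1)}$. Multiplying ideals and using the divisor bound gives
\begin{equation}\label{eq:super}
\Pi(x)^j\ll_j Y^\ve\,\Pi(x^j).
\end{equation}
Fix a smooth function $\psi\geq 0$ with compact support in $(0,\infty)$, such that $\psi\geq 1$ on $[\frac12,1]$. For a coset $\cC$, the functional equation of its partial zeta function gives
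$$
\sum_{\mathfrak a\in\cC}\psi\Big(\frac{\Nm\mathfrak a}{Z}\Big)
=\frac{\kappa Z}{n}\int\psi+\frac{Z}{\sqrt d}\sum_{\mathfrak a\in\cC'}\psi^*\Big(\frac{Z\Nm\mathfrak a}{d}\Big).
$$
Here $\cC'$ is another coset, $\kappa\ll d^\ve$ is the residue of $\zeta_K$, and $\psi^*(y)\ll_\sigma y^{-\sigma}$ for every $\sigma>0$. Summing dyadically, we find that
\begin{equation}\label{eq:dual}
\Pi(Z)\ll Y^\ve\Big(1+\frac Zn+\max_{1\leq Z'\leq Z}\frac{Z'}{\sqrt d}\,\Pi(Y^\ve d/Z')\Big).
\end{equation}
The trivial bound $\Pi(x)\ll x^{1+\ve}$ now yields
\begin{equation}\label{eq:first}
\Pi(Z)\ll Y^\ve(Z/n+\sqrt d).
\end{equation}
By \eqref{eq:super} with $j=3$, it follows that $\Pi(x)\ll Y^\ve(xn^{-1/3}+d^{1/6})$. Feeding this back into \eqref{eq:dual}, we obtain
\begin{equation}\label{eq:second}
\Pi(Z)\ll Y^\ve\big(1+Z/n+d^{1/2}n^{-1/3}+Zd^{-1/3}\big).
\end{equation}
Take $Z=Y^4$, and use \eqref{eq:first} if $d\leq Y^5$ and \eqref{eq:second} otherwise. Since $n\leq Y^{3/2}$, we get $\Pi(Y^4)\ll Y^{4+\ve}/n$ in both cases. It remains to apply \eqref{eq:super} with $j=4$.
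\end{proof}

\subsection{Proof of Theorem \ref{t:selmer}}

We may assume that no prime $p$ has $p^4\mid a_4$ and $p^6\mid a_6$. Put $h=\#\Sel_2(E)$, and let $\Sigma$ consist of $\infty$ and the primes dividing $6(4a_4^3+27a_6^2)$. Let $E_a$ be the twist $y^2=x^3+a_4a^2x+a_6a^3$, and let $r(a)$ be its rank. We regard $E_a(\QQ)/2$ as a subgroup of $\HH^1(\QQ,E[2])$.

By \cite[Thm.~3.5]{BS}, each $\alpha\in\Sel_2(E)$ is represented by a curve $w^2=g(u,v)$, where $g$ is an integral binary quartic form with invariants $I=-48a_4$ and $J=-1728a_6$. The roots of $g$ form the $E[2]$-torsor of class $\alpha$. Thus $g$ is irreducible if $\alpha\neq0$. Moreover, $\alpha\in E_a(\QQ)/2$ if and only if $aw^2=g(u,v)$ has a rational point.

A real substitution of determinant $\pm1$ takes $g$ to a form with coefficients $O(H)$, by \cite[\S 2.1]{BS}. A unimodular lattice has a primitive vector of length $O(1)$. After an integral change of variables we may therefore suppose that the leading coefficients of $g=g_0u^4+g_1u^3v+\dots+g_4v^4$ and of its Hessian satisfy $g_0\ll H$ and $U=8g_0g_2-3g_1^2\ll H^2$. With $V=g_1^3+8g_0^2g_3-4g_0g_1g_2$, we have the classical syzygy
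$$
U^3-48Ig_0^2U+64Jg_0^3=-27V^2.
$$
It shows that $(-3U,27V)$ is an integral point of $E_{144g_0}$. This is the image of the point $(u,v,w)=(1,0,1)$ on the $2$-covering $g_0w^2=g(u,v)$, so it has class $\alpha$.

Helfgott and Venkatesh \cite[Cor.~3.11]{HV} show that a Weierstrass equation of rank $r$, with integer coefficients of size $H^{O(1)}$, has $O(H^\ve 1.33^{r})$ integral points. Taking $Y$ to be a large constant multiple of $H$, we conclude that
\begin{equation}\label{eq:h}
h\ll H^\ve\sum_{0<|a|\leq Y}2^{\beta r(a)},\qquad \beta=\log_2 1.33=0.4114\dots.
\end{equation}

Now fix $\alpha\neq0$, and let $K=\QQ(\theta)$, where $g(\theta,1)=0$. This field has discriminant at most $Y^6$. We claim that
\begin{equation}\label{eq:reflect}
\#\Cl(K)[2]\gg H^{-\ve}h.
\end{equation}
Indeed, the permutation module $P$ over $\FF_2$ on the roots of $g$ has a filtration with quotients $\FF_2$, $E[2]$ and $\FF_2$. The groups $\HH^i(G_\Sigma,\FF_2)$ have order $O(H^\ve)$ for $i\leq 2$, whence $h\leq \#\HH^1(G_\Sigma,E[2])\ll H^\ve\#\HH^1(G_\Sigma,P)$. By Shapiro's lemma the last group consists of the quadratic characters of $K$ unramified outside $\Sigma$. There are $O(H^\ve\#\Cl(K)[2])$ of these, which proves the claim.

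Suppose that $a$ is square-free, that $|a|\leq Y$ and that $g(u,v)=aw^2$ with coprime integers $u,v$. Let $\mathfrak d$ be the denominator ideal of $\theta$. Then $(u-v\theta)\mathfrak d$ is an integral ideal, whose norm is $|g(u,v)|$ divided by the content of $g$. Above a prime $p\notin\Sigma$ it has at most one prime factor, necessarily of degree $1$, since the roots of $g$ are distinct modulo $p$. Hence
$$
(u-v\theta)\mathfrak d=\mathfrak b\,\mathfrak c^2\mathfrak s,
$$
where $\mathfrak s$ is square-free and supported above $\Sigma$, and $\Nm\mathfrak b$ is the part of $|a|$ prime to $\Sigma$. Thus $\mathfrak b$ lies in one of $O(H^\ve)$ cosets of $\Cl(K)^2$, and it determines $a$ up to $O(H^\ve)$ choices. Put $h_0=\min\{h,Y^{3/2}\}$. Applying Lemma \ref{lem:coset} to a suitable subgroup containing $\Cl(K)^2$, and using \eqref{eq:reflect}, we see that there are $O(H^{1+\ve}h_0^{-1/4})$ possibilities for $a$.

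The local conditions defining $\Sel_2(E)$ and $\Sel_2(E_a)$ agree away from $\Sigma$ and $a$. So $\Sel_2(E)$ meets $E_a(\QQ)/2$ in a subgroup of index $O(H^\ve)$ in the latter. On summing over $\alpha$, we deduce that
$$
\sum_{\substack{|a|\leq Y\\ a\text{ square-free}}}2^{r(a)}\ll H^{1+\ve}hh_0^{-1/4}.
$$
We sort the terms of \eqref{eq:h} by the largest square $m^2\mid a$, and apply H\"older's inequality for each $m$. Since $\beta<1/2$, this gives
$$
h\ll H^\ve\sum_{m\geq1}(Y/m^2)^{1-\beta}\big(Hhh_0^{-1/4}\big)^\beta\ll H^{1+\ve}h^\beta h_0^{-\beta/4}.
$$
According to the value of $h_0$, we obtain $h\ll H^{\gamma+\ve}$ with $\gamma=1/(1-3\beta/4)=1.446\dots$ or with $\gamma=(1-3\beta/8)/(1-\beta)=1.436\dots$. This proves Theorem \ref{t:selmer}.

\section{The families of curves and local solubility}\label{s:local}

\subsection{Line sections}

We parametrise lines by primitive vectors $s\in\ZZ^k$, where $k=5-\ell$. Each line has a binary form $f_s$ of discriminant $\Delta(s)$, and an associated binary cubic form $g_s$.

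Suppose that $\ell=3$. The dual of the curve $F=0$ is a geometrically integral sextic. By Hilbert's irreducibility theorem there is a point of $\PP^2(\QQ)$, off the curve, through which pass six distinct tangents that are conjugate over $\QQ(\sqrt{-3})$. We move it to $(0:0:1)$. For $s=(u,v)$ we put
$$
f_s(x,y)=g_s(x,y)=F(ux,vx,y).
$$
Then $\Delta$ is a binary sextic form that is irreducible over $\QQ(\sqrt{-3})$. By Chebotarev's theorem we can fix an odd prime $p_0\equiv2\bmod 3$ modulo which $\Delta$ has a simple root.

Suppose that $\ell=2$. Let $f_s$ be the restriction of $F$ to the lattice $s^\perp$, written in any basis. Its invariants $I(s)$ and $J(s)$ are forms of degrees $4$ and $6$. The form $\Delta=(4I^3-J^2)/27$ defines the dual curve, which has degree $12$, and so $\Delta$ is absolutely irreducible. We put $g_s=x^3-27Ixy^2-27Jy^3$.

In both cases the geometric Galois group of the generic $f_s$ is the full symmetric group. The curve
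$$
C_{s,t}:\quad tw^\ell=f_s(x,y)
$$
lies on $X_t$. Its Jacobian $E=E_{s,t}$ is $y^2=x^3+16\Delta t^2$ if $\ell=3$, and $y^2=x^3-27It^2x-27Jt^3$ if $\ell=2$ (see \cite{BES} and \cite{BS}).

Let $\phi:E\to\hat E$ be the $3$-isogeny with kernel $x=0$ if $\ell=3$, and multiplication by $2$ if $\ell=2$. Let $M=M_s$ and $\hat M$ be the kernels of $\phi$ and of its dual $\hat\phi$. These Galois modules are Cartier dual to each other and do not depend on $t$. When $\ell=3$ they are the twists of $\FF_3$ by $\QQ(\sqrt\Delta)$ and $\QQ(\sqrt{-3\Delta})$. When $\ell=2$ they coincide, and we count them as one module.

The roots of $f_s$ form an $M$-torsor, with class $c\in\HH^1(\QQ,M)$, and $c$ maps to the class of $C_{s,t}$ in $\HH^1(\QQ,E)$. For $N\in\{M,\hat M\}$ let $\cL_v(N)\subset\HH^1(\QQ_v,N)$ be the image of the Kummer map. It depends on $t$ only modulo $\ell$-th powers in $\QQ_v^*$. The groups $\cL_v(M)$ and $\cL_v(\hat M)$ are orthogonal complements under local duality, and $C_{s,t}(\QQ_v)\neq\emptyset$ if and only if $\res_vc\in\cL_v(M)$. We write $\Sel(N,t)$ for the corresponding Selmer group.

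\begin{lemma}\label{lem:local}
Let $p\geq5$.
\begin{enumerate}
\item If $p\nmid\Delta t$ then $\cL_p(N)=\HH^1_\ur(\QQ_p,N)$.
\item If $E$ has additive reduction and $M$ is unramified at $p$, then $\cL_p(N)$ contains no non-zero unramified class, and $\cL_p(M)\cong\hat M(\QQ_p)$.
\item Suppose that $v_p(\Delta)=1$. If $\ell=3$ then $\HH^i(\QQ_p,N)=0$ for all $i$. If $\ell=2$ and $p\nmid t$ then $\cL_p(M)=\HH^1_\ur(\QQ_p,M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is standard. For (2), let $L/\QQ_p$ be finite and unramified. Then $E(L)$ has a pro-$p$ subgroup of index at most $4$. As this also holds when $L$ splits $M$, the $\ell$-primary part of $E(L)$ is $M(L)$. The same applies to $\hat E$, so that $\hat E(L)/\phi E(L)=\hat M(L)$. Hence $\cL_p(M)\cong\hat M(\QQ_p)$ injects into $\HH^1(L,M)$ for every such $L$. The argument for $\hat M$ is symmetric.

In (3), if $\ell=3$ then inertia acts by $-1$ on both modules. If $\ell=2$ then the component group is trivial, so $E(\QQ_p^{\ur})$ is $2$-divisible. Thus $\cL_p(M)\subset\HH^1_\ur(\QQ_p,M)$, and both groups have order $\#M(\QQ_p)$.
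\end{proof}

For $\ell=3$ we put $e_v=\dim\cL_v(M)-\dim M(\QQ_v)$. This vanishes in cases (1) and (3). In case (2) we have
\begin{equation}\label{eq:e}
e_p=\begin{cases}0&\text{if $p\equiv1\bmod 3$,}\\ \pm1&\text{if $p\equiv2\bmod 3$.}\end{cases}
\end{equation}

\subsection{A supply of lines}\label{s:supply}

Let $\xi$ be large in terms of $F$, and let $S$ consist of $\infty$ and the primes up to $\xi$. The positive integers fall into finitely many classes $\tau\in\prod_{v\in S}\QQ_v^*/\QQ_v^{*\ell}$, each with a density $\delta(\tau)$. Fix $\nu\in\ZZ/2\ZZ$ and a class $\tau$ such that $X_t$ has points over $\QQ_v$ for $t\in\tau$ and $v\in S$. Implied constants may depend on $F$ and $\xi$, except that they depend only on $F$ in bounds where $\xi$ is displayed.

Let $B$ be large and let $\cP$ be the set of primes in $(B^{1.4},B^{1.45}]$. We call $s$ and $s'$ \emph{linked} if $\Delta(s)=\Delta(s')$, when $\ell=3$, or if $\Delta(s)$ and $\Delta(s')$ share a factor in $\cP$, when $\ell=2$. Put
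$$
\Sigma_s=S\cup\{p:p\mid\Delta(s)\},\qquad h_s=\#\HH^1(G_{\Sigma_s},M_s).
$$

\begin{lemma}\label{lem:supply}
There are a cube $\cR\subset[-1,1]^k$ and a residue class modulo an integer $m$ composed of primes in $S$, with the following property. Let $\cB$ be the set of vectors of this class in $B\cR$. For large $B$ there is a set $\cA\subset\cB$ of primitive vectors, with $\#\cA\geq10^{-3}\#\cB$, such that every $s\in\cA$ satisfies the following conditions.
\begin{enumerate}
\item The Galois group of $f_s$ is the full symmetric group.
\item If $t\in\tau$ then $C_{s,t}(\QQ_v)\neq\emptyset$ for $v\in S$, and for all primes $v\in\Sigma_s$ not dividing $t$.
\item If $\ell=3$ then $\sum_{v\in S}e_v\equiv\nu\bmod2$ for $t\in\tau$. Moreover, $\Delta(s)$ is a fixed integer times a square-free integer $>1$ with no prime factor in $S$.
\item If $\ell=2$ then $v_{p_s}(\Delta(s))=1$ for some $p_s\in\cP$.
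\item There are $O(B^{k-1})$ elements of $\cA$ linked to $s$.
\item We have $h_s\mu_s\ll B^{k-0.005}$, where $\mu_s=\#\{s'\in\cA:M_{s'}\cong M_s\}$.
\end{enumerate}
\end{lemma}

Note that unlinked vectors in $\cA$ have different fields $\QQ(\sqrt{\Delta})$, by (3) and (4).

\begin{proof}
Let $v\in S$. Since $X_t$ is smooth, the $x\in\QQ_v^3$ with $F(x)\in\tau_v$ form a non-empty open set. Choose a line of our family over $\QQ_v$ which meets this set and has $\Delta\neq0$. All nearby lines meet the set too. We choose $\cR$ and the residue class so that the vectors in $\cB$ are this close for each $v\in S$, and are primitive at each prime of $S$. We also arrange that $|\Delta|\gg1$ on $\cR$, and that $\Delta(s)$ has constant valuation and constant class modulo sixth powers at each prime of $S$. By Hilbert's irreducibility theorem, (1) fails for only $o(B^k)$ vectors.

\medskip
\emph{The case $\ell=3$.} If $v_p(\Delta(s))=1$, then $f_s$ has a double root and a simple root modulo $p$, so it has a root in $\QQ_p$. At $p_0$ we now replace the above choice by one in which $s$ reduces to the simple root of $\Delta$. Some lift of this root has $v_{p_0}(\Delta)=1$, so $f_s$ has a simple root modulo $p_0$ for every lift. By Hensel's lemma we may prescribe any positive value for $v_{p_0}(\Delta(s))$. The value $1$ gives $e_{p_0}=0$. An even value with $v_{p_0}(\Delta t^2)\equiv2\bmod6$ gives $e_{p_0}=\pm1$, by \eqref{eq:e}. One of these choices has the required parity. (Compare the use of such primes to change root numbers in \cite{VA}.)

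Greaves's square-free sieve \cite{Gr} applies to binary forms whose irreducible factors have degree at most $6$. It shows that $p^2\nmid\Delta(s)$ for all $p>\xi$, for a proportion $1-O(1/\xi)+o(1)$ of $s\in\cB$. Let $\cA$ consist of those that also satisfy (1). Then (2) and (3) hold.

By Bombieri and Schmidt \cite{BoS}, the equation $\Delta(s)=D$ has $O(6^{\omega(D)})$ primitive solutions. This gives (5), and it shows that $\mu_s\ll B^\ve$. Kummer theory over $K=\QQ(\sqrt{-3\Delta(s)})$ gives $h_s\ll B^\ve\#\Cl(K)[3]$. Chan and Koymans \cite[Thm.~1.1]{CK} prove that $\#\Cl(\QQ(\sqrt d))[3]\ll|d|^{0.3194}$ for square-free $d$. Hence $h_s\ll B^{1.92}$, and (6) follows.

\medskip
\emph{The case $\ell=2$.} We first discard those $s$ with $\nabla\Delta(s)\equiv0\bmod p$ for some $p>\xi$. This condition has codimension $2$, so by Ekedahl's sieve \cite{Ek} we lose a proportion $O(1/\xi)+o(1)$. The remaining $s$ are primitive. If $p>\xi$ divides $\Delta(s)$, then $f_s\bmod p$ is a smooth point of the discriminant locus, so it has one double root and two simple roots. For $p\nmid t$ the reduction of $C_{s,t}$ is then a geometrically integral nodal curve, and it has a smooth $\FF_p$-point. This gives (2).

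Following an idea of Dvornicich and Zannier \cite{DZ}, we distinguish fields by means of large ramified primes. For $p\in\cP$ and $y\in\FF_p^3$, consider the sum
$$
\sum_{s\in\FF_p^3,\ \Delta(s)=0}e^{2\pi i\,y\cdot s/p}.
$$
If $y=0$ this is $p^2+O(p^{3/2})$. Otherwise it is $O(p)$, as one sees on summing along lines through the origin, since $y\cdot s=0$ meets the dual curve in at most $12$ points. For a fixed smooth weight $\psi$ of compact support, Poisson summation therefore gives
\begin{equation}\label{eq:poisson}
\sum_{\substack{s\equiv s_0\bmod m\\ p\mid\Delta(s)}}\psi(s/B)=\frac{B^3}{m^3p}\big(1+O(p^{-1/2})\big)\int\psi+O(p).
\end{equation}
In particular each $p\in\cP$ divides $\Delta(s)$ for $O(B^{1.6})$ vectors $s\in\cB$. A non-zero value $\Delta(s)$ has at most $8$ factors in $\cP$, and so (5) will hold.

Next take $0\leq\psi\leq1$ supported in $\cR$, with integral at least half the volume of $\cR$, and sum \eqref{eq:poisson} over $p\in\cP$. By Faltings's theorem only $O(B)$ vectors have $\Delta(s)=0$, and these contribute $O(B^{2.45})$. It follows that $\Delta(s)$ has a factor in $\cP$ for a proportion at least $\frac1{16}\log\frac{29}{28}+o(1)>0.002$ of $s\in\cB$.

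We claim that only $o(B^3)$ of the remaining $s$ have $p^2\mid\Delta(s)$ for some $p\in\cP$. Such an $s$ reduces to one of $O(p)$ smooth points of the dual curve. Lift this point to a vector $s_1$ with $p^2\mid\Delta(s_1)$. Then $s$ lies in the lattice
$$
\Lambda=\{s\in\ZZ s_1+p\ZZ^3:\ \nabla\Delta(s_1)\cdot s\equiv0\bmod p^2\},
$$
which has index $p^3$. Thus $\Lambda\cap\cB$ lies in a plane. The lattices for which it lies on a line account for $O(B^{2.9})$ primitive vectors in all.

Otherwise, take independent $s,s'\in\Lambda\cap\cB$. Then $s\times s'=pjy$, where $y$ is primitive and $0<|jy|\ll B^{0.6}$. This vector is a multiple of $\nabla\Delta(s_1)$ modulo $p^2$, so $y$ is proportional to $\nabla\Delta(s_1)$ modulo $p$. By biduality $p\mid F(y)$. The $O(1)$ vectors $y$ with $F(y)=0$ account for $O(B^2)$ vectors $s$. Each of the other $O(B^{1.8})$ vectors $y$ allows $O(1)$ choices for $p$, and then at most $12$ choices for $\Lambda$. The lattice $\Lambda\cap y^\perp$ has determinant at least $p$, and so it has $O(B^2/p)=O(B^{0.6})$ points in $\cB$. This proves the claim.

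The pencil spanned by $I^3$ and $J^2$ contains $\Delta$, so all but finitely many of its members are absolutely irreducible. We discard the $O(B^2)$ vectors lying on the other members. We now have a set $\cA$ of the required size satisfying (1)--(5).

It remains to check (6). Let $K$ be the cubic field defined by $g_s$, and let $d$ be its absolute discriminant. By \cite[Thm.~1.1]{six} we have $h_s\ll B^\ve\#\Cl(K)[2]\ll B^\ve d^{0.2785}$. We also have $h_s\ll B^\ve\#\Sel_2(E_{s,1})$. Theorem \ref{t:selmer}, with $H\asymp B^2$, therefore gives
\begin{equation}\label{eq:hs}
h_s\ll B^\ve\min\{B^{2.9},d^{0.2785}\}.
\end{equation}

Suppose that $M_{s'}\cong M_s$. Then $p_s\mid\Delta(s')$, and $g_{s'}(x,1)$ has a root $\theta$ in the ring of integers of $K$. This root has trace zero and its conjugates are $O(B^2)$. The integers of trace zero form a lattice of rank $2$ and determinant $\asymp\sqrt d$. In this lattice $\theta$ is a bounded multiple of a primitive vector, because no prime $p>\xi$ divides both $I(s')$ and $J(s')$, while $v_p(\Delta(s'))$ is fixed for $p\leq\xi$. So there are $O(1+B^4/\sqrt d)$ choices for $\theta$.

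Each $\theta$ determines $I(s')$ and $J(s')$, and so confines $s'$ to an affine curve of degree at most $24$. Every component of this curve has degree at least $12$, since projection from the origin maps it onto an irreducible member of the pencil. By Pila \cite{Pi}, the curve has $O(B^{1/12+\ve})$ integral points of height at most $B$. Hence
\begin{equation}\label{eq:mus}
\mu_s\ll\min\big\{B^{1.6},\ B^{1/12+\ve}(1+B^4/\sqrt d)\big\}.
\end{equation}
On combining \eqref{eq:hs} and \eqref{eq:mus}, we find that $h_s\mu_s$ is $O(B^{2.993})$ if $d\leq B^5$, is $O(B^{2.976})$ if $B^5\leq d\leq B^8$, and is $O(B^{2.984})$ if $d\geq B^8$.
\end{proof}

\subsection{Technical lemmas on Artin representations}

For an Artin representation $\rho$ of $G$, let $r(\rho)$ be the product of its ramified primes. Put $a_\rho(p)=\operatorname{tr}\rho(\Frob_p)$ if $p\nmid r(\rho)$, and $a_\rho(p)=0$ otherwise. We need a crude large sieve of a familiar kind (cf.\ \cite{DK}).

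\begin{lemma}\label{lem:LS}
For each $A$ there is a constant $A_1$ with the following property. Let $\rho_1,\dots,\rho_J$ be distinct irreducible Artin representations, with supersoluble images of order at most $A$, and with $r(\rho_j)\leq Q$. Let $Y\geq2$, and let $b\geq 1$ be an integer with $Y^b\geq(JQ)^{A_1}$. Then, for any $|\lambda_p|\leq1$,
$$
\sum_{j\leq J}\Big|\sum_{p\leq Y}\lambda_pa_{\rho_j}(p)\Big|\ll_{A,b}JY\big(J^{-1/(2b)}+Y^{-1/b}\big)(\log Y)^{A_1}.
$$
\end{lemma}

\begin{proof}
Extend $a_{\rho_j}$ to a multiplicative function $a_j$ supported on square-free integers, and put $Z=Y^b$. If $i\neq j$, then $\rho_i\otimes\bar\rho_j$ has supersoluble image and no trivial constituent. Supersoluble groups are monomial, so its $L$-function is a product of entire Hecke $L$-functions. This differs from $\sum_d a_i(d)\overline{a_j(d)}d^{-z}$ by a factor that is holomorphic and $O(Q)$ for $\Re z\geq3/4$. The convexity bound gives
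$$
\sum_da_i(d)\overline{a_j(d)}e^{-d/Z}\ll Q^{O(1)}Z^{3/4}.
$$
If $i=j$ the sum is trivially $O(Z(\log Z)^{O(1)})$.

Let $\sigma_j$ be the inner sum in the lemma. Then $\sigma_j^b=b!\sum_d\lambda_da_j(d)+O(Y^{b-1})$, where $d$ runs over products of $b$ distinct primes up to $Y$ and $\lambda_d=\prod_{p\mid d}\lambda_p$. For suitable $|\eta_j|=1$, the Cauchy--Schwarz inequality gives
$$
\sum_j\Big|\sum_d\lambda_da_j(d)\Big|\ll Z^{1/2}\Big(\sum_{d\geq1}\Big|\sum_j\eta_ja_j(d)\Big|^2e^{-d/Z}\Big)^{1/2}\ll J^{1/2}Z(\log Z)^{O(1)}.
$$
The lemma now follows from H\"older's inequality.
\end{proof}

Given $A$, $\eta>0$ and $T$, we call a non-trivial irreducible $\rho$ \emph{exceptional} if its image has order at most $A$ and
$$
\Big|\sum_{p\leq Y}a_\rho(p)\Big|>Y(\log T)^{-A}\quad\text{for some $Y\in[T^\eta,T]$.}
$$

\begin{lemma}\label{lem:exc}
Fix $A$ and $\eta$.
\begin{enumerate}
\item For any $A_2$, if $T$ is large then every exceptional $\rho$ has $r(\rho)>(\log T)^{A_2}$.
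\item At most $(\log T)^{O(1)}$ exceptional $\rho$ have supersoluble image and $r(\rho)\leq T^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the effective Chebotarev theorem \cite{LO} for fields of bounded degree and discriminant $(\log T)^{O(1)}$. A Siegel zero comes from a quadratic subfield, by Stark \cite{St}, and is controlled by Siegel's theorem.

For (2), at the cost of a factor $2$ in the defining inequality, we may restrict $Y$ to $(\log T)^{A+3}$ values. For each of these we apply Lemma \ref{lem:LS} to any $J\leq T$ of the representations concerned, with $b$ depending only on $A$ and $\eta$. This gives $J\leq(\log T)^{O(1)}$.
\end{proof}

\subsection{Solubility at the prime factors of $t$}

We say that $s$ is \emph{suitable} at a prime $p>\xi$ if $p\nmid\Delta(s)$ and if $\Frob_p$ acts on the roots of $g_s$ as a transposition, when $\ell=3$, or as a $3$-cycle, when $\ell=2$. In either case $f_s$ has a root in $\QQ_p$. When $\ell=2$ we also have $\HH^1(\QQ_p,M)=0$. Let $\cA_n$ be the set of $s\in\cA$ that are suitable at every prime $p>\xi$ dividing $n$.

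From now on we take
$$
B=(\log T)^C,
$$
where $C$ is a sufficiently large constant.

\begin{lemma}\label{lem:sieve}
We have $\#\cA_t\geq B^{k-0.001}$ for all $t\leq T$ in the class $\tau$, with $O(\xi^{-1/2}\delta(\tau)T)+o(T)$ exceptions.
\end{lemma}

\begin{proof}
We may assume that $\omega(t)\leq2\log\log T$. Let $d$ be a product of at most $2\log\log T$ distinct primes exceeding $\xi$, and let $p>\xi$ be a prime larger than all of them. Call $(d,p)$ \emph{bad} if
$$
\#\cA_d\geq4^{-\omega(d)}\#\cA\quad\text{and}\quad\#\cA_{dp}<\tfrac14\#\cA_d.
$$
If $t$ is not divisible by $dp$ for any bad pair, then $\#\cA_t\geq4^{-\omega(t)}\#\cA\geq B^{k-0.001}$.

Consider first the primes $p\leq B^{1/4}$. By the Chebotarev theorem over finite fields, the suitable classes modulo $p$ have density at least $0.3$. Let $\psi_p$ be their indicator function minus its mean. For $p\neq p'$ we have $\sum_{s\in\cB}\psi_p(s)\psi_{p'}(s)\ll B^{-1/2}\#\cB$. Bessel's inequality therefore gives
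$$
\sum_{\xi<p\leq B^{1/4}}\Big|\sum_{s\in\cA_d}\psi_p(s)\Big|^2\leq2\,\#\cB\,\#\cA_d.
$$
So each $d$ forms a bad pair with at most $10^6\cdot4^{\omega(d)}$ of these primes. Sorting $d$ by its largest prime factor $p'$, we see that the sum of $1/(dp)$ over these pairs is
$$
\ll\frac1\xi+\sum_{p'>\xi}\frac{(\log p')^4}{p'^2}\ll\xi^{-1/2}.
$$
Here $dp\leq\sqrt T$, so $dp$ divides $(1+o(1))\delta(\tau)T/(dp)$ of the integers $t\leq T$ in $\tau$. This contribution is acceptable.

Now consider the primes $p\in(Y/2,Y]$ with $p>B^{1/4}$, where $Y\leq T$. For fixed $d$, only $O(1)$ of them divide $\Delta(s)$ for more than $1\%$ of the $s\in\cA_d$. The splitting field of $g_s$ has two non-trivial irreducible representations, of dimensions $1$ and $2$. If $(d,p)$ is any other bad pair, then the character table of $S_3$ shows that
$$
\Big|\sum_{s\in\cA_d}a_{\rho_s}(p)\Big|\geq\tfrac1{100}\#\cA_d
$$
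for one of the two choices of $\rho_s$.

By Lemma \ref{lem:supply}(5) we can split $\cA_d$ into $O(B^{k-1})$ sets of pairwise unlinked vectors. Within each set the $\rho_s$ are distinct. We apply Lemma \ref{lem:LS} to each set, taking $b$ to be an absolute constant and $\lambda_p$ to be the sign of the last sum at the primes in question. Since $\#\cA_d\geq B^{k-1/2}$, the number of such primes is $O(YB^{-1/(4b)}(\log T)^{A_1})$. After summing over $d\leq T$ and dyadic $Y$, these pairs account for $O(TB^{-1/(4b)}(\log T)^{A_1+2})$ integers $t$. This is $o(T)$ when $C$ is large.
\end{proof}

\section{Global solubility}\label{s:global}

We keep $\tau$ as in \S \ref{s:supply}. Fix an integer $n\leq T$ with $\omega(n)\leq2\log\log T$, which is not divisible by $p^2$ for any $p>\xi$. Let $\cQ$ be the set of primes $q>\xi$, in a fixed class modulo $3$, such that $q\nmid n$ and $nq\in\tau$. We assume that $\cQ$ is non-empty. When $\ell=3$ we choose $\nu$ so that
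\begin{equation}\label{eq:parity}
\nu+\#\{p\mid nq:\ p>\xi,\ p\equiv2\bmod3\}\ \text{ is odd for $q\in\cQ$.}
\end{equation}
Throughout this section $s$ belongs to $\cA_n$. We put $\Sigma=\Sigma_s$ if $\ell=2$, and $\Sigma=\Sigma_s\cup\{p:p\mid n\}$ if $\ell=3$.

\subsection{Selmer groups of the twists}

Each group $\Sel(N,t)$ carries the Cassels--Tate pairing $\langle\ ,\ \rangle_t$, which is alternating with values in $\FF_\ell$. Let $R$ be its radical on $\Sel(M,t)$. Let $\hat R$ be its radical on $\Sel(\hat M,t)$ if $\ell=3$, and put $\hat R=0$ if $\ell=2$. The following criterion is a variant of \cite[Cor.~1.3]{CTS}.

\begin{lemma}\label{lem:crit}
If $R=\FF_\ell c$ and $\hat R=0$, then $C_{s,t}$ has a rational point with $w\neq0$.
\end{lemma}

\begin{proof}
When $\ell=3$ the sequence $0\to\Sel(M,t)\to\Sel_3(E)\to\Sel(\hat M,t)$ is exact. The last map lands in $\hat R$, since $\langle\phi x,y\rangle=\langle x,\hat\phi y\rangle$. Hence $\Sel_\ell(E)=\Sel(M,t)$ in both cases. As $E(\QQ)[\ell]=0$, the $\ell$-torsion of the divisible part of $\Sel_{\ell^\infty}(E)$ lies in $R$. So $\Sha(E)$ is finite, by Theorem \ref{t:converse}, and the pairing on it is non-degenerate and alternating.

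It follows that $\Sha(E)[\ell]$ has even dimension, and so does the radical of the pairing on it. This radical is the image of $R$, and must therefore vanish. Thus $C_{s,t}$ has a rational point. It has $w\neq0$ because $f_s$ is irreducible.
\end{proof}

Let $q\in\cQ\setminus\Sigma$, and let $u=u(q)$ be the class of $q$ in $\prod_{v\in\Sigma}\QQ_v^*/\QQ_v^{*\ell}$. Let $V(N)$ be the subgroup of $\HH^1(G_\Sigma,N)$ cut out by the conditions $\cL_v(N)$ for $t=nq$ and $v\in\Sigma$. It depends on $q$ only through $u$. By Lemma \ref{lem:supply}(2) and suitability, $V(M)$ contains the non-zero class $c$.

We call $q$ \emph{admissible} for $s$ if the following hold:
\begin{itemize}
\item for each $N$, the space $\HH^1_\ur(\QQ_q,N)$ has dimension at most $1$, and $\res_q$ maps $V(N)$ onto it, with kernel $V_0(N)$, say;
\item $V_0(M)$ contains $c$ and has odd dimension;
\item if $\ell=3$ then $V_0(\hat M)$ has even dimension.
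\end{itemize}
The class $u$ and the kernels $V_0(N)$ make up the \emph{type} of $q$. The next step is a standard argument from Mazur and Rubin \cite{MR}.

\begin{lemma}\label{lem:sel}
If $q$ is admissible then $\Sel(N,nq)=V_0(N)$ for each $N$.
\end{lemma}

\begin{proof}
At primes outside $\Sigma\cup\{q\}$ the local condition for $nq$ is the unramified one. When $\ell=2$ this includes the remaining divisors of $n$, where the local cohomology vanishes. Thus $V_0(N)\subset\Sel(N,nq)$.

Conversely, let $y\in\Sel(N,nq)$, and let $N'$ be the Cartier dual of $N$. The local pairings of $y$ with any $x\in V(N')$ vanish away from $q$. By reciprocity they vanish at $q$ too. Hence $\res_qy$ is orthogonal to $\HH^1_\ur(\QQ_q,N')$, and so it is unramified. Lemma \ref{lem:local}(2) now shows that $\res_qy=0$.
\end{proof}

We shall compute densities of primes by means of Haar measure on $G$. Let $G_1\subset G$ be the subgroup fixing $\mu_\ell$ and every cyclic extension of $\QQ$ of degree $\ell$. The coset of $G_1$ containing $\Frob_q$ determines $u(q)$, and whether $q\in\cQ$.

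\begin{lemma}\label{lem:indep}
Let $s,s'\in\cA_n$ have $M_s\not\cong M_{s'}$, and fix a coset of $G_1$. Let $N$ run over the modules of both $s$ and $s'$, and let $G_0\subset G$ be the subgroup acting trivially on all of them. Then $G_1$ acts on $M_s\times M_{s'}$ through a product of two cyclic groups of order $5-\ell$, and evaluation of cocycles gives a surjection
$$
G_0\cap G_1\to\prod_N\Hom(V(N),N).
$$
The corresponding statement holds for $s$ alone.
\end{lemma}

\begin{proof}
If $\ell=2$, the two cubic fields are not isomorphic, so the image of $G$ in $S_3\times S_3$ contains $A_3\times A_3$. If $\ell=3$, then $-3$, $\Delta(s)$ and $\Delta(s')$ are independent modulo squares, by Lemma \ref{lem:supply}(3). This proves the first assertion. It also shows that $G/G_0$ has a normal subgroup of order prime to $\ell$ with no fixed vectors in $N$, whence $\HH^1(G/G_0,N)=0$.

The modules $N$ are absolutely simple and pairwise non-isomorphic. If the evaluation map were not onto, some non-zero $x\in V(N)$ would therefore vanish on $G_0\cap G_1$. Since $G$ acts trivially on $G_0/(G_0\cap G_1)$ and $N^G=0$, the class $x$ would vanish on $G_0$. But then $x=0$.
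\end{proof}

It follows that, given the coset of $G_1$ and the action of $\Frob_q$ on the modules, the maps $\res_q:V(N)\to\HH^1_\ur(\QQ_q,N)$ are independent and uniformly distributed. Let $\varpi_s(u)$ be the conditional probability that $q$ is admissible, given the coset.

\begin{lemma}\label{lem:adm}
Either $\varpi_s(u)=0$ or $\varpi_s(u)\geq 2/27$. If $\ell=3$ it is always positive. If $\ell=2$ it is positive for exactly one of any two classes $u$ that differ only at $p_s$.
\end{lemma}

\begin{proof}
Put $a=\dim V(M)\geq1$. If $a$ is even, a random linear form on $V(M)$ is non-zero and kills $c$ with probability at least $\ell^{-1}(1-\ell^{-1})$.

Let $\ell=2$. If $a$ is odd, we need $\Frob_q$ to have order $3$ on $M$. This requires $(\frac{\Delta(s)}{q})=1$, and then has probability $2/3$. If $a$ is even, we need $(\frac{\Delta(s)}{q})=-1$, and then the probability is at least $1/4$. Changing $u$ at $p_s$ changes this symbol, by quadratic reciprocity. It does not change $V(M)$, by Lemma \ref{lem:local}(3).

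Let $\ell=3$ and put $\hat a=\dim V(\hat M)$. The Greenberg--Wiles formula \cite[Thm.~8.7.9]{NSW} gives $a-\hat a=\sum_{v\in\Sigma}e_v$. By \eqref{eq:e} and \eqref{eq:parity}, this is odd precisely when $q\equiv1\bmod3$. We need $(\frac{\Delta(s)}{q})=(-1)^a$ and $(\frac{-3\Delta(s)}{q})=-(-1)^{\hat a}$, and these two conditions are therefore equivalent. They hold with probability $1/2$. Hence $\varpi_s(u)\geq\frac12\cdot\frac29\cdot\frac23$.
\end{proof}

\subsection{The Cassels--Tate pairing}

We treat the pairing on $\Sel(M,t)$. The case of $\hat M$ follows on interchanging $E$ and $\hat E$. Let $\tilde M=\hat\phi^{-1}(M)$, so that there is an exact sequence
$$
0\to\hat M\to\tilde M\to M\to0.
$$
The group $\mu_\ell$ acts on both curves, and acts trivially on $M$ and $\hat M$. For $a\in M$ with a lift $\tilde a\in\tilde M$, the rule $\zeta\otimes a\mapsto\zeta\tilde a-\tilde a$ is a Galois isomorphism $\mu_\ell\otimes M\to\hat M$. It turns the Weil pairing into a perfect pairing $[\ ,\ ]:M\times M\to\FF_\ell$.

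Fix an admissible type, and take cocycles $x,y$ on $G_\Sigma$ representing elements of $V_0(M)$. The class of $x\cup y$ in $\HH^2(G_\Sigma,\FF_\ell)$ vanishes at each $v\in\Sigma$. Indeed, over $\QQ_v(\mu_\ell)$ the isogenies $\phi$ and $\hat\phi$ are isomorphic, so the Kummer image is isotropic there. By Poitou--Tate duality, the locally trivial classes are dual to the classes of $\Sigma$-units that are $\ell$-th powers at every $v\in\Sigma$, and such units are $\ell$-th powers in $\QQ$. Hence $x\cup y=d\gamma$ for a continuous cochain $\gamma:G_\Sigma\to\FF_\ell$.

Suppose that $\sigma\in G$ has $x(\sigma)=(\sigma-1)a$ and $y(\sigma)\in(\sigma-1)M$. Then we put
$$
\theta_{x,y}(\sigma)=\gamma(\sigma)-[a,y(\sigma)].
$$
This is independent of the choice of $a\in M$. For $\ell=2$ the following formula is essentially that of Smith \cite{Sm} and Morgan \cite{Mo}.

\begin{lemma}\label{lem:CT}
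If $q$ and $q'$ are admissible primes of the given type, then
$$
\langle x,y\rangle_{nq'}-\langle x,y\rangle_{nq}=\pm\big(\theta_{x,y}(\Frob_{q'})-\theta_{x,y}(\Frob_q)\big),
$$
where the sign does not depend on $q$ or $q'$.
\end{lemma}

\begin{proof}
We use the Weil pairing definition from \cite[\S 12.2]{PS}, pushed forward by $\phi$ when $\ell=3$. Take $t=nq$. Lift $x$ to a cochain $\tilde x$ with values in $\tilde M$, and write $d\tilde x\cup y=d\epsilon$, with $\epsilon$ a $2$-cochain in $\overline\QQ^*$. At a place $v$ we have $x=dP$ for some $P\in E(\overline\QQ_v)$. Put $x_v=d\tilde P$, where $\hat\phi\tilde P=P$. Then
$$
\langle x,y\rangle_t=\sum_v\inv_v\big((\tilde x-x_v)\cup y-\epsilon\big).
$$

The curves for $nq'$ are the twists of those for $nq$ by a Kummer cocycle $\chi:G\to\mu_\ell$ attached to $(q'/q)^{\pm1}$. If $b$ is a cochain in $M$ with a lift $\tilde b$, its twisted coboundary is $d'\tilde b=d\tilde b+\chi\cup b$. We may therefore keep $\tilde x$ and take $\epsilon'=\epsilon-\chi\cup\gamma$. The local term at $v$ then changes by the invariant of
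$$
(x_v-x_v')\cup y+\chi\cup\gamma.
$$

If $v\in\Sigma$, then $\chi$ vanishes on a suitable decomposition group and we may take $x_v'=x_v$, so there is no change. If $v\notin\Sigma$ and $v\nmid nqq'$, then all the cochains are unramified, and again there is no change.

At each remaining place $x$ is locally trivial, say $x=da$ with $a\in M$. We may take $x_v=d\tilde a$ and $x_v'=d\tilde a+\chi\cup a$. The change is then the invariant of $\chi\cup(\gamma-a\cup y)$, in which $\gamma-a\cup y$ is an unramified character. Up to a fixed sign, this is the valuation of $q'/q$ times the value of that character at $\Frob_v$.
\end{proof}

\begin{lemma}\label{lem:uniform}
Let $s,s'\in\cA_n$ have $M_s\not\cong M_{s'}$. Condition on a coset of $G_1$, and on an admissible type for each of $s$ and $s'$. Then the pairings on the spaces $V_0(N)$, for all the modules of $s$ and $s'$, are independent and uniformly distributed alternating forms. The same holds for $s$ alone.
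\end{lemma}

\begin{proof}
Choose a basis $x_1,x_2,\dots$ for each $V_0(N)$, and cochains $\gamma_{ij}$ for $i<j$ as above. By Lemma \ref{lem:CT} it is enough to show that the functions $\theta_{x_i,x_j}$ are independent and uniform.

Let $\sigma_1,\sigma_2\in G_0\cap G_1$, and put $z=\sigma_1^{-1}\sigma_2^{-1}\sigma_1\sigma_2$. Every cocycle with values in one of the modules vanishes at $z$. So right translation by $z$ preserves the event on which we have conditioned. The identity $d\gamma_{ij}=x_i\cup x_j$ gives
$$
\theta_{x_i,x_j}(\sigma z)-\theta_{x_i,x_j}(\sigma)=\gamma_{ij}(z)=[x_i(\sigma_2),x_j(\sigma_1)]-[x_i(\sigma_1),x_j(\sigma_2)].
$$
By Lemma \ref{lem:indep}, the values at $\sigma_1$ and $\sigma_2$ of all the basis cocycles can be prescribed freely. Take them all to be zero, except for $x_i(\sigma_2)$ and $x_j(\sigma_1)$ in one module. This shifts one chosen function by an arbitrary constant and fixes all the others. The lemma follows from the invariance of Haar measure.
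\end{proof}

\subsection{A weight that detects rational points}

Consider a random alternating form on $\FF_\ell^{\,j}$. A given non-zero vector lies in the radical with probability $\ell^{1-j}$, and two given independent vectors do so with probability $\ell^{3-2j}$. So the order of the radical has mean less than $\ell+1$, and bounded mean square.

For an admissible prime $q$, let $R$ and $\hat R$ be the radicals for $t=nq$, and put
$$
W^0_s(q)=\ell^{\dim V_0(M)-1}\,\mathbf 1_{c\in R}\,\big(\ell^2+1-\#R/\ell-\#\hat R\big).
$$
If $c\in R$, then $R/\FF_\ell c$ and $\hat R$ have even dimension. Thus $W^0_s(q)>0$ forces $R=\FF_\ell c$ and $\hat R=0$.

Fix the type of $q$. By Lemma \ref{lem:uniform}, the event $c\in R$ has probability $\ell^{1-\dim V_0(M)}$. Given this event, the induced form on $V_0(M)/\FF_\ell c$ is uniformly distributed. Hence $W_s^0$ has conditional mean square $O(\#V_0(M))$. Its conditional mean $\kappa$ depends only on the type, and exceeds $5-3-1=1$ if $\ell=2$, or $10-4-4=2$ if $\ell=3$. We define
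$$
W_s(q)=\frac{4-\ell}{\kappa\,\varpi_s(u)}\,W^0_s(q)
$$
for admissible $q$, and $W_s(q)=0$ otherwise. By Lemma \ref{lem:crit},
\begin{equation}\label{eq:detect}
W_s(q)>0\ \Longrightarrow\ X_{nq}\text{ has a rational point with $w\neq0$.}
\end{equation}
We write $\EE$ for the limiting mean value over $q\in\cQ$.

\begin{lemma}\label{lem:var}
Suppose that $\#\cA_n\geq B^{k-0.001}$, and let $W$ be the average of $W_s$ over $s\in\cA_n$. Then $\EE(W-1)^2\ll B^{-0.003}$.
\end{lemma}

\begin{proof}
Given a coset of $G_1$, the mean of $W_s$ is $(4-\ell)\mathbf 1_{\varpi_s(u)>0}$. Lemma \ref{lem:adm} therefore gives $\EE W_s=1$. We also have $\#V_0(M)\leq3^{\omega(n)}h_s$, so that $\EE W_s^2\ll B^{0.001}h_s$.

Suppose that $M_s\not\cong M_{s'}$. By Lemmas \ref{lem:indep} and \ref{lem:uniform}, the mean of $W_sW_{s'}$ on a coset is the product of the two means. Thus $\EE W_sW_{s'}\leq4$. If moreover $s$ and $s'$ are unlinked, then $\EE W_sW_{s'}=1$. This is clear when $\ell=3$. When $\ell=2$ it follows from Lemma \ref{lem:adm}, since $p_s\notin\Sigma_{s'}$ and $p_{s'}\notin\Sigma_s$.

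For pairs with isomorphic modules we use $2|W_sW_{s'}|\leq W_s^2+W_{s'}^2$. Parts (5) and (6) of Lemma \ref{lem:supply} now give
$$
\EE(W-1)^2\ll\frac{B^{k-1}+B^{0.001}\max_sh_s\mu_s}{\#\cA_n}\ll B^{-0.003}.\qedhere
$$
\end{proof}

The field that governs $W$ is too large for a direct use of the effective Chebotarev theorem. However, $W_s$ is built from functions that involve only small fields.

\begin{lemma}\label{lem:expand}
There is an absolute constant $A_0$ with the following property. Extend $(W-1)^2$ by zero to the primes outside $\cQ$. Then, at all but $O(B^{A_0})$ primes,
$$
(W(q)-1)^2=\sum_\rho c_\rho a_\rho(q),\qquad\sum_\rho|c_\rho|\ll B^{A_0}.
$$
Each $\rho$ is irreducible, has image of order at most $A_0$, and is unramified outside the sets $\Sigma$ of some pair $s,s'\in\cA_n$. If $\ell=3$ its image is supersoluble.
\end{lemma}

\begin{proof}
The spaces $V(N)$ have order $B^{O(1)}$, and the kernels $V_0(N)$ have codimension at most $1$. So there are $B^{O(1)}$ types for each $s$. Membership of $\cQ$ and the class $u$ are detected by Dirichlet characters of order dividing $6$. The dimension of $\HH^1_\ur(\QQ_q,N)$ depends only on the action of $\Frob_q$ on $N$. When this dimension is at most $1$, any subspace $V'\subset V(N)$ satisfies
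$$
\mathbf 1_{\res_qV'=0}=\frac1{\#V'}\sum_{x\in V'}\frac{\ell\,\mathbf 1_{\res_qx=0}-1}{\ell-1}.
$$
Applied to $V(N)$ and its hyperplanes, this detects the kernels. On a fixed type, an element $x\in V_0(N)$ lies in the radical if and only if
$$
\frac1{\#V_0(N)}\sum_{y\in V_0(N)}e^{2\pi i\langle x,y\rangle_{nq}/\ell}=1,
$$
the sum being $0$ otherwise. This expresses $\mathbf 1_{c\in R}$, $\#R$ and $\#\hat R$ in terms of the functions $\theta_{x,y}(\Frob_q)$, by Lemma \ref{lem:CT}.

Thus $(W-1)^2$ is a sum of $B^{O(1)}$ terms of size $B^{O(1)}$. Each term involves at most two vectors $s$, and a bounded number of Dirichlet characters, cocycles and cochains $\gamma$. The action on $N$, together with $x$, $y$ and $\gamma$, defines a homomorphism from $G_\Sigma$ to a group of block triangular matrices on $\FF_\ell\oplus N\oplus\FF_\ell$. So each term factors through a quotient of $G$ of bounded order, with the stated ramification.

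If $\ell=3$, this quotient has a normal Sylow $3$-subgroup with quotient of exponent at most $2$. Its chief factors are then cyclic, so it is supersoluble. Finally, we average each term under conjugation and expand it in irreducible characters.
\end{proof}

\subsection{Proof of the main results}

Fix $\eta\in(0,1)$, and take $A=(A_0+1)C$ in the definition of exceptional representations. Suppose that $n\leq T^{1-\eta}$, that $\#\cA_n\geq B^{k-0.001}$, and that no representation in Lemma \ref{lem:expand} is exceptional. The coefficient of the trivial representation there is at most $\EE(W-1)^2$, and we always have $W\ll B^{O(1)}$. Call $t$ \emph{insoluble} if $X_t$ has no rational point with $w\neq0$. By \eqref{eq:detect} and Lemma \ref{lem:var}, we obtain
\begin{equation}\label{eq:final}
\#\{q\in\cQ:\ q\leq T/n,\ nq\text{ insoluble}\}\leq\sum_{\substack{q\in\cQ\\ q\leq T/n}}(W(q)-1)^2\ll B^{-0.003}\,\frac Tn.
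\end{equation}

If $\ell=2$, or if $n=1$, then all the representations have $r(\rho)\ll B^{24}$. By Lemma \ref{lem:exc}(1), none of them is exceptional. Taking $n=1$ and $C$ large, and summing over the finitely many choices of $\tau$ and $\cQ$, we obtain Theorem \ref{t:prime}.

We turn to Theorems \ref{t:cubic} and \ref{t:quartic}. Consider the $t\leq T$ for which $X_t$ is everywhere locally soluble, and write $t=nq$ with $q$ the largest prime factor. Apart from $O((\eta+\xi^{-1})T)+o(T)$ values, we have $q\geq T^\eta$ and $\omega(t)\leq2\log\log T$, and no $p>\xi$ has $p^2\mid t$. We apply Lemma \ref{lem:sieve} for each $\tau$ and both values of $\nu$. Since $\sum_\tau\delta(\tau)\leq1$, we may discard a further $O(\xi^{-1/2}T)+o(T)$ values and assume that $\#\cA_n\geq\#\cA_t\geq B^{k-0.001}$.

Suppose that $\ell=3$ and that an exceptional $\rho$ occurs for $n$. Then $r(\rho)\mid nd$ for some positive integer $d\leq B^{13}$. Hence $r(\rho)\leq T^2$, and $t$ is divisible by $r(\rho)/\gcd(r(\rho),d)$. By Lemma \ref{lem:exc}, the number of such $t$ is at most
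$$
T\sum_\rho\sum_{d\leq B^{13}}\frac{d}{r(\rho)}\leq TB^{26}(\log T)^{O(1)-A_2}.
$$
This is $o(T)$, since $A_2$ is arbitrary.

For all remaining $t$ the bound \eqref{eq:final} applies. Summing it over $n$, $\tau$ and $\cQ$ gives $O(B^{-0.003}T\log T)=o(T)$. Thus the insoluble $t$ for which $X_t$ is everywhere locally soluble have upper density $O(\eta+\xi^{-1/2})$. We now let $\eta\to0$ and $\xi\to\infty$. This proves Theorem \ref{t:quartic}. It also proves Theorem \ref{t:cubic}, since $tw^3=F(x)$ with $w\neq0$ gives $t=F(x/w)$.

\end{document}
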